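\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Rs}{\tilde{X}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Gs}{\mathsf{G}}
\newcommand{\Gsm}{\mathsf{G}^{\mathrm{sm}}}
\newcommand{\ctop}{\chi_{\mathrm{top}}}
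\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[The number of indecomposable reflexive modules]{The number of indecomposable reflexive modules over normal surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the indecomposable reflexive modules of any given rank over any complex normal surface singularity. These modules usually have moduli, and we count them by the Euler characteristic of their parameter space. We prove that this number depends only on the link, and we compute it from the resolution graph.

As an application, we express the number of indecomposable modules of rank two through the Casson--Walker invariant. In particular, for a singularity of splice type it is one quarter of the Milnor number.

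The results extend to all singularities and all ranks the enumerative part of the McKay correspondence, and of the rank one classification of N\'emethi and Romano-Vel\'azquez.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,x)$ be a complex normal surface singularity with link $\Sigma$. Denote by $\Ind_r(X)$ the set of isomorphism classes of indecomposable reflexive $\cO_{X,x}$-modules of rank $r$. For a quotient singularity the McKay correspondence \cite{McK,AV,Es} identifies $\Ind_r(X)$ with the set of irreducible $r$-dimensional representations of $\pi_1(\Sigma)$. Thus the number of its elements is a topological invariant.

For other singularities only parts of the picture are known. Kahn \cite{Ka} and Drozd, Greuel and Kashuba \cite{DGK} described the reflexive modules over the log canonical singularities. The special modules were classified by Wunram \cite{Wu} in the rational case, and by Fern\'andez de Bobadilla and Romano-Vel\'azquez \cite{BR} in the Gorenstein case. N\'emethi and Romano-Vel\'azquez \cite{NR} classified the modules of rank one over rational and minimally elliptic singularities. They pointed out that in the rational case the answer is topological: it is indexed by $H:=H_1(\Sigma,\ZZ)$.

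There are two obstacles to going further. A list in all ranks cannot be expected, since the problem is wild already for the minimally elliptic singularities which are not log canonical \cite{DG}. Moreover, $\Ind_r(X)$ depends on the analytic structure. If $\Sigma$ is a rational homology sphere, then $\Ind_1(X)$ consists of $|H|$ copies of $\CC^{p_g}$, and the geometric genus $p_g$ is not topological.

In this article we show that the \emph{number} of indecomposable modules is nevertheless always topological. The set $\Ind_r(X)$ is parametrized by an algebraic variety, which is unique up to cutting and pasting (see Section~\ref{sec:models}). We denote its Euler characteristic by $a_r(X)$. If $\Ind_r(X)$ is finite, this is its cardinality. Our main result (Corollary~\ref{cor:top}) is the following.

\begin{theorem*}
For every complex normal surface singularity $(X,x)$ and every $r\geq 1$, the integer $a_r(X)$ depends only on the oriented link $\Sigma$. It is zero if $\Sigma$ is not a rational homology sphere.
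\end{theorem*}

No hypothesis is made on the singularity (such as rational or Gorenstein), or on the modules (such as special or flat).

The invariance follows from a formula. Let $\Gamma$ be the graph of a good resolution. We consider the trees $T$ which are branched covers of $\Gamma$. Each edge $\varepsilon$ of $T$ has a degree $d_\varepsilon$, each vertex $u$ has a ramification profile $\nu(u)$, and $T$ has an intersection matrix with determinant $\pm\det T$. To a profile $\nu$ we attach a universal rational number $c(\nu)$, defined by Macdonald polynomials (see Section~\ref{sec:pre}). Our second result (Theorem~\ref{th:main}) determines all the $a_r(X)$ recursively.

\begin{theorem*}
Suppose that $\Sigma$ is a rational homology sphere and that $\Gamma$ has at least two vertices. Then
\[
\sum_{n\mid r}\frac{a_{r/n}(X)}{n^2}=\sum_{T}\frac{\det T}{|\Aut T|}\,\prod_{\varepsilon}d_\varepsilon^{\,2}\,\prod_{u}c(\nu(u)),
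\]
where $T$ runs over the finitely many trees which cover $\Gamma$ with degree $r$.
\end{theorem*}

For $r=1$ this says $a_1(X)=|H|$. In rank two the Casson--Walker invariant $\lambda(\Sigma)$ appears. We use Lescop's normalization, so $\lambda(\Sigma(2,3,5))=-1$. Let $K$ be the canonical class of the resolution and $V$ the set of vertices of $\Gamma$. Our application (Theorem~\ref{th:rank2} and Corollary~\ref{cor:casson}) is the following.

\begin{theorem*}
If $\Sigma$ is a rational homology sphere, then
\[
a_2(X)=-3|H|\,\lambda(\Sigma)-\frac{|H|^2}{8}\,(K^2+|V|)+\frac{|H|(|H|-1)}{4}.
\]
In particular, a complete intersection with integral homology sphere link satisfies the Casson invariant formula of Neumann and Wahl \cite{NW} if and only if $a_2(X)$ is one quarter of its Milnor number.
\end{theorem*}

The closest earlier formula is on the side of representations. Boden and Curtis \cite{BC} for Brieskorn spheres, and Mu\~noz-Ech\'aniz \cite{ME} for all Seifert homology spheres, obtained one quarter of the Milnor number as the Euler characteristic of the variety of irreducible $SL(2,\CC)$-representations.

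If $X$ is weighted homogeneous, the $\CC^*$-action reduces the count to graded modules, that is, to parabolic bundles on one curve. These were counted by Schiffmann \cite{Sch} and Mellit \cite{Me2}. In general there is no such action on $X$. We obtain a substitute by reducing to a finite field $\FF_q$ and counting pairs $(M,\theta)$, where $\theta$ is a map from $M$ to $M\otimes\omega$. By duality this does not change the count, and now $\FF_q^*$ acts by scaling $\theta$. Modulo $q-1$ only the pairs with small $\theta$ survive. Such a pair has a unique semistable extension across the exceptional divisor, and the deformations of this extension away from the divisor are unobstructed. At this point the analytic structure of $X$ drops out.

Several ingredients are borrowed. The passage from indecomposable bundles to Higgs fields goes back to the work on curves \cite{Sch,MS,DGT}, and Higgs fields were applied to thickened curves in \cite{BKP}. The semistable extension is constructed by Langton's method \cite{La}; compare Chen and Sun \cite{CS} for the blow-up of a smooth point. The count on each exceptional component is the one of Mellit \cite{Me2} and of Fedorov, Soibelman and Soibelman \cite{FSS}.

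The article is arranged as follows. Section~\ref{sec:pre} collects the facts we need on graphs, root stacks and parabolic Higgs bundles. In Section~\ref{sec:models} we construct the semistable extensions and the parameter spaces. In Section~\ref{sec:count} we reduce the count over a finite field to the exceptional divisor. In Section~\ref{sec:main} we prove the first two theorems, and in Section~\ref{sec:rank2} we treat rank two. The Appendix contains a lemma on $q$-series.

\section{Preliminaries}\label{sec:pre}

\subsection{Setting and notation}
Completion gives a bijection on isomorphism classes of reflexive modules, compatible with direct sums \cite{El}. Hence we take $X=\operatorname{Spec}R$, where $(R,\mm)$ is a complete normal two-dimensional local $k$-algebra with residue field $k$. The field $k$ will be $\CC$, a finite field, or the algebraic closure of a finite field.

We fix a good resolution $\Rs\to X$ with exceptional divisor $E=\sum_{v\in V}E_v$ and dual graph $\Gamma$. We assume that $|V|\geq2$, that two components meet at most once, and that the components and the nodes are defined over $k$. Let $e_v=E_v^2$, let $\delta_v$ be the valency of $v$, and let $L=\bigoplus_v\ZZ E_v$. We identify reflexive modules with vector bundles on $U:=\Rs\setminus E$. The following consequence of negative definiteness will be used three times:
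\begin{equation}\label{eq:neg}
\text{if $l\in L\otimes\QQ$ and $l>0$, then $(l,E_v)<0$ for some $E_v$ in the support of $l$.}
\end{equation}

The \emph{mass} of a groupoid is the sum of $1/|\Aut|$ over its isomorphism classes. We write $(y)_m=(1-y)(1-y^2)\cdots(1-y^m)$.

\subsection{Covers of the resolution graph}
A \emph{cover} of $\Gamma$ is a finite graph $T$, possibly with multiple edges, with a map of graphs $T\to\Gamma$ and with positive integers $d_u$ and $d_\varepsilon$ attached to its vertices and edges. We require that for each vertex $u$ over $v$, and each edge of $\Gamma$ at $v$, the numbers $d_\varepsilon$ of the edges at $u$ over that edge form a partition of $d_u$. These $\delta_v$ partitions are the \emph{profile} $\nu(u)$. The sum of the $d_u$ over a vertex $v$ does not depend on $v$; it is the \emph{degree} of $T$. Automorphisms of $T$ are taken over $\Gamma$ and preserve the numbers $d_u,d_\varepsilon$.

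Let $I_T$ be the symmetric matrix with diagonal entries $d_ue_v$, whose $(u,u')$-entry is the sum of the $d_\varepsilon$ over the edges joining $u$ to $u'$. It is negative definite. Indeed, for a real vector $y\neq0$ put $\bar y_v=(\sum_{u\mapsto v}d_uy_u^2)^{1/2}$. The Cauchy--Schwarz inequality gives $y^{t}I_Ty\leq(\sum_v\bar y_vE_v)^2<0$. We set $\det T:=\det(-I_T)>0$.

From now on we fix a bound $r_0$ for the ranks. We also fix a common multiple $N$ of the numbers $\det T$ for all covers of degree at most $r_0$. We assume that $N$ is invertible in $k$.

\subsection{Root stacks}\label{ss:root}
Let $\sigma\colon\cX=\cX_N\to\Rs$ be the stack obtained by extracting an $N$-th root of each $E_v$. Every $l\in\frac1NL$ defines a line bundle $\cO(l)$ on $\cX$. If $l>0$ it also defines a closed substack, again denoted by $l$. Put $\cE_v=E_v/N$ and $\cE=E/N$. Degrees on $\cE_v$ are normalized so that $\cO(l)$ has degree $(l,E_v)$; they lie in $\frac1N\ZZ$. Let $\omega$ be the canonical bundle of $\cX$, and set
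\[
\Lambda:=\omega(\cE)=\sigma^*\omega_{\Rs}(E).
\]
A \emph{Higgs bundle} on $\cX$, or on a closed substack, is a vector bundle $F$ with a map $\theta\colon F\to F\otimes\Lambda$. On $\cE_v$ it has the usual notions of semistability and Harder--Narasimhan filtration, defined by $\theta$-invariant subbundles. We use the standard dictionary with parabolic bundles (see \cite{Bo}).

\begin{enumerate}
\item[(a)] Locally on $\Rs$, a vector bundle $F$ on $\cX$ is a sum of line bundles $\cO(l)$. The $E_v$-coefficients of these $l$, taken modulo $\ZZ$ and represented in $[0,1)$, are the \emph{weights} of $F$ along $E_v$. The functor $\sigma_*$ is exact and $\sigma_*\cO(l)=\cO(\lfloor l\rfloor)$.
\item[(b)] A vector bundle $W$ on $\cE_v$ splits canonically as $\bigoplus_\alpha\cO(\alpha E_v)\otimes W_{v,\alpha}$. Here $\alpha$ runs over the weights, and $W_{v,\alpha}$ is a parabolic bundle on $E_v$, marked at the nodes. The summand of weight $\alpha$ has degree $\alpha e_v\rk W_{v,\alpha}+\operatorname{pardeg}W_{v,\alpha}$. The fibre of $W$ at $\cE_v\cap\cE_w$ is a representation of $\boldsymbol{\mu}_N\times\boldsymbol{\mu}_N$. Its isotypic part of type $(\alpha,\beta)$ is the graded piece of weight $\beta$ of the flag of $W_{v,\alpha}$.
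\item[(c)] A Higgs field on $W$ is a collection of logarithmic Higgs fields on the $W_{v,\alpha}$ which preserve the flags. Its value at a node is the graded residue. Subbundles and degrees correspond, so semistability is not affected if we replace $N$ by a multiple.
\end{enumerate}

\subsection{Vanishing and duality}
The first lemma is a version of the Grauert--Riemenschneider vanishing theorem.

\begin{lemma}\label{lem:van}
Let $F,G$ be vector bundles on $\cX$. Suppose that on every $\cE_v$ the maximal slope of $F$ is at most the minimal slope of $G$. Then $H^1(\cX,\sHom(F,G)\otimes\omega)=0$.
\end{lemma}
\begin{proof}
By the theorem on formal functions it suffices to prove the vanishing on every cycle $l>0$. Choose $v$ as in \eqref{eq:neg}. The kernel of the restriction from $l$ to $l-\cE_v$ is $\sHom(F,G)\otimes\omega(\cE_v-l)|_{\cE_v}$. Its $H^1$ is dual to $\Hom(G|_{\cE_v},F(l)|_{\cE_v})$, which is zero for reasons of slope. We conclude by induction on $l$.
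\end{proof}

\begin{corollary}\label{cor:det}
Consider the vector bundles on $\cX$ whose Harder--Narasimhan slopes on the $\cE_v$ lie in a fixed bounded interval. Let $Z\geq\cE$ be a cycle with all $(Z,E_v)$ sufficiently negative. Then for any two such bundles
\[
H^1(\cX,\sHom(F,F')(-Z))=H^1(\cX,\sHom(F,F')\otimes\Lambda(-Z))=0.
\]
Restriction to $Z$ is a bijection on isomorphism classes of such bundles, and $F$ is indecomposable if and only if $F|_Z$ is.
\end{corollary}
\begin{proof}
The vanishing follows from Lemma~\ref{lem:van}. Hence morphisms lift from $Z$ to $\cX$, and a morphism which is invertible on $Z$ is invertible. Every bundle on $Z$ extends to $\cX$, because the obstructions lie in $H^2$ of sheaves on curves, and by Grothendieck's existence theorem.
\end{proof}

For a vector bundle $F$ on $\cX$ consider Wahl's local Euler characteristic \cite{Wa}
\[
\gamma(F):=\dim H^0(U,F)/H^0(\cX,F)+h^1(\cX,F).
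\]

\begin{lemma}\label{lem:dual}
We have $\gamma(F)=\gamma(F^\vee\otimes\omega)$.
\end{lemma}
\begin{proof}
By (a) we have $\sigma_*(F^\vee\otimes\omega)=(\sigma_*F)^\vee\otimes\omega_{\Rs}$, so we may work on $\Rs$. The local cohomology sequence gives $\gamma(F)=h^1_E(F)+h^1(F)-\rk\rho_F$, where $\rho_F\colon H^1_E(F)\to H^1(F)$ is the natural map. By duality, $H^1_E(F)$ is dual to $H^1(F^\vee\otimes\omega)$, and $H^1(F)$ is dual to $H^1_E(F^\vee\otimes\omega)$. The maps $\rho_F$ and $\rho_{F^\vee\otimes\omega}$ are transposed up to sign, since both are induced by the cup product $H^1_E(F)\times H^1_E(F^\vee\otimes\omega)\to H^2_E(\omega)\to k$.
\end{proof}

\subsection{Parabolic Higgs bundles on the projective line}\label{ss:P1}
Let $Y_1,\dots,Y_\delta$ be sets of variables, $\delta\geq1$. Let $p_\nu$ be the power sum symmetric functions and $\tilde H_\nu$ the modified Macdonald polynomials. Put $\Exp(f)=\exp(\sum_{n\geq1}\Psi_n(f)/n)$, where $\Psi_n$ raises all variables, including $q$ and $t$, to the $n$-th power. Following Hausel, Letellier and Rodriguez-Villegas \cite{HLV}, define $\HH_\delta(q,t)$ by
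\begin{equation}\label{eq:HLV}
\sum_{\nu}\frac{\prod_{i=1}^{\delta}\tilde H_\nu[Y_i;q,t]}{\prod_{s\in\nu}(q^{a(s)}-t^{l(s)+1})(q^{a(s)+1}-t^{l(s)})}=\Exp\left(\frac{\HH_\delta(q,t)}{(q-1)(1-t)}\right).
\end{equation}
The sum is over all partitions, and $a(s),l(s)$ are the arm and leg lengths. By \cite{Me1} the monomial coefficients of $\HH_\delta$ are polynomials in $q$ and $t$. For a tuple $\nu=(\nu_1,\dots,\nu_\delta)$ of partitions of the same positive integer, define $\eta(\nu;q)\in\QQ[q]$ and $c(\nu)\in\QQ$ by
\[
\HH_\delta(q,1)=\sum_\nu\eta(\nu;q)\prod_{i=1}^\delta\frac{p_{\nu_i}[Y_i]}{|\Aut\nu_i|},\qquad c(\nu)=\sum_n\frac{\eta(\nu/n;1)}{n^3}.
\]
Here $\Aut\nu_i$ permutes equal parts, and $n$ runs over the common divisors of all the parts. In degree one, $\HH_\delta$ is $\prod_ip_1[Y_i]$, so that $\eta=c=1$.

Fix $\delta$ points of $\PP^1_\CC$ and a slope $\tau$. Write $Y_i=(y_{i1},y_{i2},\dots)$, and fix weights $0\leq\beta_{i1}\leq\beta_{i2}\leq\dots<1$. For a flag type $\mathbf r=(r_{ij})$ of rank $r$, let $\mathcal M_{\mathbf r}$ be the stack of semistable parabolic Higgs bundles of slope $\tau$ whose residues send each step of the flags to the next one. It is of finite type, and it is empty unless
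\begin{equation}\label{eq:int}
\tau r-\textstyle\sum_{i,j}\beta_{ij}r_{ij}\in\ZZ.
\end{equation}

\begin{theorem}[{\cite[\S\S1.3--1.4]{FSS}}, see also \cite{Me2}]\label{th:FSS}
In the Grothendieck ring of stacks over $\CC$, with $q=[\mathbb A^1]$,
\[
\sum_{\mathbf r}q^{\,r^2-\sum_i\sum_{j<j'}r_{ij}r_{ij'}}\,[\mathcal M_{\mathbf r}]\prod_{i,j}y_{ij}^{r_{ij}}=\Exp\left(\frac{\HH_\delta(q,1)^{\mathrm{int}}}{1-q^{-1}}\right),
\]
where the superscript means that we keep only the monomials satisfying \eqref{eq:int}.
\end{theorem}

In \cite{FSS} the argument of $\Exp$ is written in terms of the coefficients of high powers of $t$ in $q\,\HH_\delta(q,t)/((q-1)(1-t))$. Since $\HH_\delta$ is polynomial in $t$, these coefficients equal $\HH_\delta(q,1)/(1-q^{-1})$.

\section{Semistable models and parameter spaces}\label{sec:models}

\subsection{Higgs modules}
For a reflexive module $M$ set $\Phi(M):=H^0(U,\sEnd M\otimes\omega)$. A \emph{Higgs module} is a pair $(M,\theta)$ with $\theta\in\Phi(M)$. Its characteristic polynomial has coefficients $c_i(\theta)\in H^0(U,\omega^{\otimes i})$.

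\begin{definition}
A Higgs module is \emph{small} if every $c_i(\theta)$ extends to a section of $\omega_{\Rs}(E)^{\otimes i}$ which vanishes at the nodes of $E$. A Higgs bundle on $\cX$ or on $\cE$ is \emph{balanced} if its restriction to every $\cE_v$ is semistable of degree zero. A \emph{model} of $(M,\theta)$ is a Higgs bundle on $\cX$ which extends it.
\end{definition}

A Higgs module with a model is small if and only if $\theta$ is nilpotent at the nodes of $\cE$. By Gauss's lemma, a direct sum is small if and only if its summands are.

\begin{proposition}\label{prop:model}
(1) Every small Higgs module of rank $r\leq r_0$ has a balanced model on $\cX$.

(2) Every morphism of Higgs modules extends to their balanced models. In particular, the balanced model is unique.
\end{proposition}
\begin{proof}
\textit{(2)} Let $F,F'$ be the models, and let $l\geq0$ be the smallest cycle such that the morphism sends $F$ to $F'(l)$. Suppose that $l>0$, and choose $v$ as in \eqref{eq:neg}. By minimality, $F|_{\cE_v}\to F'(l)|_{\cE_v}$ is not zero. It goes from a semistable Higgs bundle of slope zero to one of negative slope. This is impossible.

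\textit{(1)} We first work on $\cX'=\cX_{N'}$, where $N'$ is a large multiple of $N$, invertible in $k$. Put $\cE'_v=E_v/N'$. The constants in the estimates below depend only on $\Gamma$ and $r_0$.

\emph{Step 1.} Call a model \emph{nef} if all the Higgs quotient bundles of its restrictions to the $\cE'_v$ have non-negative degree. The characteristic polynomial is integral at the generic point of each $E_v$, so there is a $\theta$-stable lattice at that point. The reflexive extension of $M$ by these lattices is a model, and a sufficiently positive twist of it is nef.

Regard $c_1(F)$ as a rational cycle. If $F$ is nef, then $(c_1(F),E_v)\geq0$ for all $v$, hence $c_1(F)\leq0$. A strict inclusion of models adds a non-zero effective element of $\frac1{N'}L$ to $c_1$. Therefore there is a nef model $F$ which is maximal for inclusion.

Let $S\subset F|_{\cE'_v}$ be the first step of the Harder--Narasimhan filtration of this Higgs bundle, with quotient $Q$. Then $F':=\ker(F(\cE'_v)\to Q(\cE'_v))$ is a model which strictly contains $F$, and we have
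\[
0\to Q\to F'|_{\cE'_v}\to S(\cE'_v)\to0.
\]
On the other components $F\to F'$ is generically an isomorphism, so $F'$ is nef there. By maximality, $S(\cE_v')$ must have negative slope. Thus all the Harder--Narasimhan slopes of the Higgs bundle $F|_{\cE'_v}$ lie in $[0,|e_v|/N')$.

\emph{Step 2.} The weights of $F$ define a cover $T$ of degree $r$. Its vertices are the pairs $u=(v,\alpha)$, where $\alpha$ is a weight along $E_v$ and $d_u$ is its multiplicity. Its edges are the non-zero isotypic parts at the nodes, with their dimensions. Let $\boldsymbol\alpha$ be the vector of weights. By \ref{ss:root}(b), the summand of $F|_{\cE'_v}$ indexed by $u$ has degree congruent to $(I_T\boldsymbol\alpha)_u$ modulo $\ZZ$. By Step~1 this degree is $O(1/N')$. There are finitely many $T$, and $NI_T^{-1}$ is integral. Hence all the weights are within $\epsilon$ of $\frac1N\ZZ$, for some $\epsilon\in\frac1{N'}\ZZ$ with $\epsilon=O(1/N')$. We may assume that $2\epsilon<1/N$.

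\emph{Step 3.} Let $\pi\colon\cX'\to\cX$ be the natural map, and put $G:=\pi_*(F(\epsilon E))$. This is a model on $\cX$. Locally it is obtained by rounding each weight to the nearest point of $\frac1N\ZZ$, so
\begin{equation}\label{eq:round}
\pi^*G(-\epsilon E)\subset F\subset\pi^*G(\epsilon E).
\end{equation}
The degree of $G$ on $\cE_v$ is therefore $O(1/N')$. It lies in $\frac1N\ZZ$, so it is zero for large $N'$.

Suppose that $G|_{\cE_v}$ has a semistable Higgs quotient $Q$ of negative slope. This slope is at most $-1/(rN)$. The pull-back $\pi^*Q$ is a vector bundle on the divisor $E_v/N$ of $\cX'$. Let $t\in\frac1{N'}\ZZ$ be the largest number such that the image of $F\to\pi^*Q(\epsilon E)$ is divisible by the equation of $tE_v$. By \eqref{eq:round} we have $0\leq t\leq2\epsilon$. We obtain a non-zero map of Higgs bundles
\[
F|_{\cE'_v}\to\pi^*Q(\epsilon E-tE_v)|_{\cE'_v}.
\]
The target is semistable by \ref{ss:root}(c), and its slope is negative for large $N'$. This contradicts the nefness of $F$. Hence $G$ is balanced.
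\end{proof}

In particular, taking $\theta=0$, the reflexive modules of rank at most $r_0$ are equivalent to the balanced vector bundles of these ranks on $\cX$.

\subsection{Parameter spaces}
Let $k=\CC$. A \emph{variety} is a reduced scheme of finite type. A \emph{family} over a variety $S$ is a compatible system of vector bundles on the schemes $nE\times S$, $n\geq1$. Each $s\in S(\CC)$ gives a vector bundle $F_s$ on $\Rs$, hence a reflexive module $F_s|_U$.

\begin{definition}
A \emph{parameter space} for $\Ind_r(X)$ is a variety $P$, with a surjective morphism $S\to P$ and a family over $S$, such that $s\mapsto F_s|_U$ induces a bijection $P(\CC)\to\Ind_r(X)$. We set $a_r(X):=\ctop(P(\CC))$.
\end{definition}

\begin{lemma}
The bijection between two parameter spaces $P,P'$ has constructible graph. Hence $a_r(X)$ depends neither on the parameter space nor on the resolution.
\end{lemma}
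\begin{proof}
We pull both families back to a common resolution. We have $F_s|_U\cong F'_{s'}|_U$ if and only if for some $m$ there are maps $f\colon F_s\to F'_{s'}(mE)$ and $f'\colon F'_{s'}\to F_s(mE)$ such that $f'f$ agrees on $(2m+1)E$ with the natural map $F_s\to F_s(2mE)$. Indeed, $f'f$ is then an automorphism of $F_s$. Fix $m$. The slopes in a family are bounded, so by Lemma~\ref{lem:van} (with $N=1$) the existence of $f,f'$ can be tested on one cycle $Z$, independent of $(s,s')$. By Chevalley's theorem it is a constructible condition.

Thus the graph in $P\times P'$ is a countable union of constructible sets. Their projections cover $P(\CC)$. Since $\CC$ is uncountable, finitely many of them already cover it. So the graph is constructible, and it has the same Euler characteristic as $P$ and as $P'$.
\end{proof}

By Artin's algebraization theorem \cite{Ar}, $\Rs\to X$ is obtained by completion from a resolution of an algebraic surface. We spread it out over a finitely generated ring $A\subset\CC$ containing $1/N$. After enlarging $A$, every homomorphism $A\to k$ gives a singularity $X_k$ as in Section~\ref{sec:pre}, with the same decorated graph $\Gamma$.

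\begin{proposition}\label{prop:par}
For $r\leq r_0$ there is an $A$-scheme $P_r$ of finite type such that $P_r(k)=\Ind_r(X_k)$ for algebraically closed $k$, compatibly with the Galois action. The variety $P_r\otimes\CC$ is a parameter space. Over a finite field, $X_k$ has finitely many reflexive modules of rank $r$.
\end{proposition}
\begin{proof}
Choose $Z$ as in Corollary~\ref{cor:det} for the slope zero. By Proposition~\ref{prop:model}, reflexive modules correspond bijectively to vector bundles on $Z$ which are balanced on $\cE$, and indecomposables correspond to indecomposables. Semistability is open and bounded, so the bundles of rank $r$ form an algebraic stack of finite type over $A$. This proves the last claim.

The geometrically indecomposable bundles form a constructible subset of this stack. We stratify this subset into gerbes over reduced affine schemes \cite[Th\'eor\`eme 11.5]{LMB}, and let $P_r$ be the disjoint union of these schemes. Let $S$ be an affine atlas of the gerbes over $\CC$. The universal bundle on $Z\times S$ extends to all thickenings, since $H^2$ vanishes. Applying $\sigma_*$ we get the required family.
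\end{proof}

\section{Counting reflexive modules over a finite field}\label{sec:count}

Let $\ell>r_0$ be a prime. We choose a field $k=\FF_q$ over $A$ such that
\begin{equation}\label{eq:field}
q\equiv1\pmod\ell\qquad\text{and}\qquad|P_r(\FF_{q^e})|\equiv a_r(X)\pmod\ell\quad\text{for all $r\leq r_0$, $e\geq1$}.
\end{equation}
To do this, we take a closed point of $\operatorname{Spec}A[1/\ell]$ in the open set where the $\FF_\ell$-cohomology with compact supports of the $P_r$ is locally constant. We then enlarge its residue field until Frobenius acts trivially on this cohomology and on the $\ell$-th roots of unity. The trace formula gives \eqref{eq:field}. In this section all objects are over $k$, and all series in $z$ are taken modulo $z^{r_0+1}$.

The groups $\End M$ and $\Phi(M)$ are compact. We give each of them the Haar measure of total volume one. Let $\Phi(M)^{\mathrm{sm}}$ be the set of small $\theta$. Define
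\[
\Gs=\sum_M\frac{1}{\vol\Aut M}\,z^{\rk M},\qquad\Gsm=\sum_M\frac{\vol\Phi(M)^{\mathrm{sm}}}{\vol\Aut M}\,z^{\rk M},
\]
where $M$ runs over the isomorphism classes of all reflexive modules, including zero.

\subsection{Reduction to small Higgs modules}

\begin{proposition}\label{prop:cong}
The series $(1-q^{-1})\log\Gsm$ has coefficients in $\ZZ_{(\ell)}$, and
\[
(1-q^{-1})\log\Gsm\equiv\sum_{r,n\geq1}\frac{a_r(X)}{n^2}\,z^{rn}\pmod\ell.
\]
\end{proposition}
\begin{proof}
\emph{Step 1. The congruence holds for $\Gs$.} For an indecomposable $M$, let $\FF_{q^{d}}$, $d=d(M)$, be the residue field of $\End M$. For pairwise distinct indecomposables we have $\vol\Aut(\bigoplus M_i^{m_i})=\prod_i(q^{-d(M_i)})_{m_i}$. By the Krull--Schmidt theorem and Euler's identity,
\[
\log\Gs=\sum_{M\text{ indec.}}\ \sum_{n\geq1}\frac{z^{n\rk M}}{n\,(1-q^{-nd(M)})}.
\]
By Galois descent and Lang's theorem, the indecomposables of rank $rd$ with $d(M)=d$ correspond to the Frobenius orbits of length $d$ in $P_r(\bar k)$. By \eqref{eq:field} and M\"obius inversion, the number of such orbits is congruent to $a_r(X)$ if $d=1$, and to zero if $1<d\leq r_0$. Finally, $(1-q^{-1})/(1-q^{-nd})\equiv1/(nd)$ modulo $\ell$.

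\emph{Step 2. Passage to a finite category.} Let $\mathcal I_i\subset H^0(U,\omega^{\otimes i})$ be the submodule of sections of $\omega_{\Rs}(E)^{\otimes i}$ which vanish at the nodes. It has finite colength. Choose $n\geq1$ such that $\mm^n$ annihilates the quotients for all $i\leq r_0$. Then, in ranks at most $r_0$, the class of $c_i(\theta)$ modulo $\mathcal I_i$ depends only on the class $\bar\theta$ of $\theta$ in $\Phi(M)/\mm^n\Phi(M)$. In particular, smallness depends only on $\bar\theta$.

Consider the category of pairs $B=(M,\bar\theta)$. Its morphisms are the elements of $\Hom(M,M')/\mm^n$ which commute with the Higgs fields modulo $\mm^n$. Isomorphisms and idempotents lift to the modules, so this is a Krull--Schmidt category with finite sets of morphisms. Let $B_1,B_2,\dots$ be its finitely many indecomposables of rank at most $r_0$, and let $\FF_{q^{d_i}}$ be the residue field of $\End B_i$. This field lifts to a subalgebra of the endomorphism ring of the underlying module, by Hensel's lemma. Hence $d_i$ divides the rank of $B_i$, and it is prime to $\ell$.

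Counting the orbits of $\Aut M$ on $\Phi(M)/\mm^n$ gives
\[
\frac1{\vol\Aut M}=\sum_{B=(M,\bar\theta)}\frac{|\End M/\mm^n|}{|\Phi(M)/\mm^n|\cdot|\Aut B|},
\]
a sum over isomorphism classes. The small $B$ contribute $\vol\Phi(M)^{\mathrm{sm}}/\vol\Aut M$. For $B=\bigoplus B_i^{m_i}$ we have $|\Aut B|=|\End B|\prod_i(q^{-d_i})_{m_i}$. So the summand has the form $q^{\sum b_{ij}m_im_j}/\prod_i(q^{-d_i})_{m_i}$, with integers $b_{ij}$. Introduce a variable $y_i$ for each $B_i$, and write
\begin{equation}\label{eq:F}
\log\sum_{m}\frac{q^{\sum b_{ij}m_im_j}}{\prod_i(q^{-d_i})_{m_i}}\,y^m=\sum_mf_m\,y^m.
\end{equation}
We write $f_B$ for $f_m$. Substituting $y_i=z^{\rk B_i}$ we get $\log\Gs=\sum_Bf_Bz^{\rk B}$. If we first set $y_i=0$ for the $B_i$ which are not small, we get
\[
\log\Gsm=\sum_{B\text{ small}}f_B\,z^{\rk B}.
\]
By Lemma~\ref{lem:poles} in the Appendix, $(q-1)f_B\in\ZZ_{(\ell)}$.

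\emph{Step 3. Scaling.} The group $k^*$ acts by $(M,\bar\theta)\mapsto(M,a\bar\theta)$. This permutes the $B_i$ and preserves \eqref{eq:F}, so $f_B$ is constant on orbits. If $B$ is not small, then $c_i(\theta)\notin\mathcal I_i$ for some $i\leq r_0$. An element $a$ which fixes the isomorphism class of $B$ satisfies $a^ic_i(\theta)\equiv c_i(\theta)$ modulo $\mathcal I_i$, hence $a^i=1$. Since $i<\ell$ and $\ell\mid q-1$, the length of the orbit of $B$ is divisible by $\ell$. Therefore $(q-1)(\log\Gs-\log\Gsm)\equiv0$ modulo $\ell$, and Step~1 finishes the proof.
\end{proof}

\subsection{Reduction to the exceptional divisor}
The next statement is an exact equality. Its right hand side involves only the reduced curve $\cE$.

\begin{proposition}\label{prop:mass}
We have
\[
\Gsm=\sum_{(W,\theta_0)}\frac{q^{\chi(\cE,\sEnd W)}}{|\Aut(W,\theta_0)|}\,z^{\rk W},
\]
where the sum is over the balanced Higgs bundles on $\cE$ which are nilpotent at the nodes.
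\end{proposition}
\begin{proof}
Fix $(W,\theta_0)$. By Proposition~\ref{prop:model}, it suffices to compute the contribution to $\Gsm$ of those $(M,\theta)$ whose balanced model restricts to $(W,\theta_0)$, up to isomorphism.

For a vector bundle $F$ on $\cX$ with $F|_\cE\cong W$, let $\Phi_F$ be the set of Higgs fields $\theta$ on $F$ with $(F,\theta)|_\cE\cong(W,\theta_0)$. By the uniqueness of balanced models, the sets $\Phi_F\subset\Phi(M)$ are disjoint as $F$ runs over the extensions of a given $M$. The group $\Aut M$ permutes these extensions, and the stabilizer of $F$ is its open subgroup $\Aut F$. Hence the contribution is
\begin{equation}\label{eq:contr}
\sum_F\frac{\vol\Phi_F}{\vol\Aut F},
\end{equation}
where $F$ runs over isomorphism classes, and volumes are measured in $\Phi(F|_U)$ and $\End(F|_U)$.

\emph{Step 1. Passage to a cycle.} Put $\cA=\sEnd F$. For a cycle $Z\geq\cE$, let $m(Z)$ be the mass of the groupoid of Higgs bundles on $Z$ whose restriction to $\cE$ is isomorphic to $(W,\theta_0)$. Put $\kappa(Z)=\chi(Z,\cA)-\chi(Z,\cA\otimes\Lambda)$; this depends only on $W$ and $Z$.

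Take $Z$ as in Corollary~\ref{cor:det}. The subgroup $H^0(\cX,\cA)$ has volume $q^{h^1(\cA)-\gamma(\cA)}$. It maps onto $H^0(Z,\cA)$, and $h^1(\cA)=h^1(Z,\cA)$. So each fibre has volume $q^{-\gamma(\cA)-\chi(Z,\cA)}$. The same holds for $\cA\otimes\Lambda$. The sets $\Aut F$ and $\Phi_F$ are unions of such fibres. Since $\cA$ is self-dual, Lemma~\ref{lem:dual} and the sequence $0\to\cA\otimes\omega\to\cA\otimes\Lambda\to\cA\otimes\Lambda|_\cE\to0$ give
\[
\gamma(\cA)-\gamma(\cA\otimes\Lambda)=\gamma(\cA\otimes\omega)-\gamma(\cA\otimes\Lambda)=\chi(\cE,\cA\otimes\Lambda).
\]
As $F\mapsto F|_Z$ is a bijection on isomorphism classes, \eqref{eq:contr} equals
\begin{equation}\label{eq:contr2}
q^{\chi(\cE,\cA\otimes\Lambda)}\cdot q^{\kappa(Z)}\,m(Z).
\end{equation}

\emph{Step 2. The number $q^{\kappa(Z)}m(Z)$ is the same for all $Z\geq\cE$.} Let $Z>\cE$. By \eqref{eq:neg} there is $v$ with $Z':=Z-\cE_v\geq\cE$ and $(Z-\cE,E_v)<0$. The ideal of $Z'$ in $Z$ is $\mathcal J=\cO(-Z')|_{\cE_v}$, and its square is zero. The extensions of a Higgs bundle from $Z'$ to $Z$ are governed by the complex
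\[
C=\bigl[\ \sEnd W\otimes\mathcal J\xrightarrow{\ [\theta_0,\,\cdot\,]\ }\sEnd W\otimes\Lambda\otimes\mathcal J\ \bigr]
\]
in degrees $0$ and $1$. The obstruction lies in $H^2(C)$. If it vanishes, the extensions form a torsor under $H^1(C)$, and each has automorphism group $H^0(C)$.

The canonical bundle of $\cE_v$ is $\omega(\cE_v)|_{\cE_v}$, and $\Lambda^{-1}\otimes\mathcal J^{-1}\otimes\omega(\cE_v)=\cO(Z-\cE)|_{\cE_v}$. So by Serre duality $H^2(C)$ is dual to the space of maps of Higgs bundles
\[
W|_{\cE_v}\to W(Z-\cE)|_{\cE_v}.
\]
Both are semistable, of slopes $0$ and $(Z-\cE,E_v)<0$. Hence $H^2(C)=0$. The groupoid of extensions therefore has mass $q^{-\chi(C)}=q^{\kappa(Z')-\kappa(Z)}$, whatever the Higgs bundle on $Z'$. This gives $q^{\kappa(Z)}m(Z)=q^{\kappa(Z')}m(Z')$, and the claim follows by induction.

Putting $Z=\cE$ in \eqref{eq:contr2} we obtain $q^{\chi(\cE,\sEnd W)}/|\Aut(W,\theta_0)|$.
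\end{proof}

\section{The number of indecomposable reflexive modules}\label{sec:main}

We first dispose of the links with positive first Betti number.

\begin{proposition}\label{prop:b1}
If $\Sigma$ is not a rational homology sphere, then $a_r(X)=0$ for all $r$.
\end{proposition}
\begin{proof}
In this case $\operatorname{Pic}^0(E)$ is a non-zero semi-abelian variety. Take $r_0=r$, and enlarge the field in \eqref{eq:field} so that $\operatorname{Pic}^0(E)$ has a $k$-point of order $\ell$. Since $\ell$ is invertible in $k$, this point lifts to a line bundle of order $\ell$ on $\Rs$. By Proposition~\ref{prop:model}(2) it is not trivial on $U$, even over $\bar k$. Tensoring with it defines an action of $\ZZ/\ell$ on $P_r(k)$. The action is free, as one sees by taking determinants, because $\ell>r$. Hence every prime $\ell>r$ divides $a_r(X)$.
\end{proof}

In the rest of the article $\Sigma$ is a rational homology sphere. Thus $\Gamma$ is a tree, $E_v\cong\PP^1$ for all $v$, and $\det\Gamma=|H|$. We will use finitely many of the identities of Theorem~\ref{th:FSS}, for the curves $E_v$ marked at the nodes. After enlarging $A$, they hold for the masses over every finite field over $A$.

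\subsection{Gluing at the nodes}
For $\nu$ a partition of $n\leq r_0$, let $\xi_\nu$ be a nilpotent $n\times n$ matrix over $\FF_q$ of Jordan type $\nu$. Let $z_\nu$ be the order of its centralizer in $GL_n(\FF_q)$. For $\rho=(\rho_1,\dots,\rho_{r_0})$ with sum $n$, let $f_\rho(\nu)$ be the number of decreasing flags with quotients of dimensions $\rho_i$ such that $\xi_\nu$ sends each step to the next one. In the variables $Y=(y_1,\dots,y_{r_0})$ put
\[
J_\nu[Y]=\sum_\rho q^{-\sum_{i<j}\rho_i\rho_j}f_\rho(\nu)\,y^\rho.
\]
We use the scalar product on symmetric functions for which the $p_\nu$ are orthogonal and
\begin{equation}\label{eq:pair}
\langle p_\nu,p_\nu\rangle=|\Aut\nu|\prod_i\nu_i(1-q^{-\nu_i}).
\end{equation}
The following is a form of the orthogonality of Hall--Littlewood polynomials.

\begin{lemma}\label{lem:HL}
The $J_\nu$ are an orthogonal basis of the symmetric polynomials of degree $n$, and $\langle J_\nu,J_\nu\rangle=q^{-n^2}z_\nu$.
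\end{lemma}
\begin{proof}
The sum $\sum_\nu f_\rho(\nu)f_{\rho'}(\nu)/z_\nu$ is the mass of the groupoid of vector spaces with two flags and an endomorphism lowering both. The relative position of the flags is a matrix $(a_{ij})$ with row sums $\rho$ and column sums $\rho'$. The stabilizer of the two flags has order $q^{\sum_{i\leq i',j\leq j'}a_{ij}a_{i'j'}}\prod(q^{-1})_{a_{ij}}$, and there are $q^{\sum_{i<i',j<j'}a_{ij}a_{i'j'}}$ endomorphisms lowering both. The ratio is $q^{-(\sum\rho_i^2+\sum\rho_j'^2)/2}/\prod(q^{-1})_{a_{ij}}$. Hence
\[
\sum_{\nu}\frac{J_\nu[Y]J_\nu[Y']}{q^{-n^2}z_\nu}=\sum_{\sum a_{ij}=n}\ \prod_{i,j}\frac{(y_iy'_j)^{a_{ij}}}{(q^{-1})_{a_{ij}}}=\sum_\nu\frac{p_\nu[Y]p_\nu[Y']}{\langle p_\nu,p_\nu\rangle},
\]
the last step by Euler's identity. The right hand side is a tensor whose rank equals the number of terms on the left. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:graphs}
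We have
\[
\log\Gsm=\sum_{T}z^{\deg T}\,\frac{\det T}{|\Aut T|}\,\prod_\varepsilon d_\varepsilon(1-q^{-d_\varepsilon})\prod_u\sum_{n}\frac{\eta(\nu(u)/n;q^n)}{n^2(1-q^{-n})},
\]
where $T$ runs over the connected covers of $\Gamma$, and $n$ over the common divisors of the parts of $\nu(u)$.
\end{proposition}
\begin{proof}
We evaluate the sum in Proposition~\ref{prop:mass}. A Higgs bundle on $\cE$ consists of Higgs bundles on the $\cE_v$, together with isomorphisms of their fibres at the nodes which respect the group actions and the Higgs fields. By \ref{ss:root}, a balanced one is given by the following data:
\begin{itemize}
\item for all $v$ and $\alpha$, a semistable parabolic Higgs bundle $W_{v,\alpha}$ on $E_v$ of slope $-\alpha e_v$;
\item for every edge $vw$ and all $\alpha,\beta$, an isomorphism between the piece of weight $\beta$ of $W_{v,\alpha}$ and the piece of weight $\alpha$ of $W_{w,\beta}$ at this node, matching the graded residues up to sign.
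\end{itemize}
If the two graded residues are nilpotent of the same type $\nu$, there are $z_\nu$ such isomorphisms; if their types differ there are none. Let $n_{vw}^{\alpha\beta}$ be the dimension of these pieces. Then
\[
\chi(\cE,\sEnd W)=\sum_{v,\alpha}\chi_{v,\alpha}-\sum_{vw}\sum_{\alpha,\beta}(n_{vw}^{\alpha\beta})^2,\qquad\chi_{v,\alpha}:=(\rk W_{v,\alpha})^2-\sum_w\sum_{\beta<\beta'}n_{vw}^{\alpha\beta}n_{vw}^{\alpha\beta'}.
\]

Introduce a set of $r_0$ variables $Y_{vw}^{\alpha\beta}$ for every oriented edge and every pair of weights. Put
\[
\mathsf P_{v,\alpha}=\sum_{W_{v,\alpha}}\frac{q^{\chi_{v,\alpha}}}{|\Aut W_{v,\alpha}|}\prod_{w,\beta}J_{\nu(w,\beta)}[Y_{vw}^{\alpha\beta}].
\]
The sum is over the semistable parabolic Higgs bundles of slope $-\alpha e_v$ with nilpotent graded residues, and $\nu(w,\beta)$ are their Jordan types. By Lemma~\ref{lem:HL}, $\Gsm$ is obtained from $\prod_{v,\alpha}\mathsf P_{v,\alpha}$ by taking the scalar product \eqref{eq:pair} between $Y_{vw}^{\alpha\beta}$ and $Y_{wv}^{\beta\alpha}$, for all edges and all weights. The variable $z$ records the total rank at any one vertex.

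Expanding the $J_\nu$ means refining the flags so that the residues lower them. We give all the steps inside the piece of weight $\beta$ the same weight $\beta$, so semistability is unchanged. The powers of $q$ in $J_\nu$ and in $q^{\chi_{v,\alpha}}$ combine to the power in Theorem~\ref{th:FSS}. Therefore
\[
\mathsf P_{v,\alpha}=\exp\Bigl(\sum_{n\geq1}\frac{\Psi_n(\HH_{\delta_v}(q,1)^{\mathrm{int}})}{n(1-q^{-n})}\Bigr),
\]
where $\tau=-\alpha e_v$, and the variables at the node $E_v\cap E_w$ are the union of the $Y_{vw}^{\alpha\beta}$ over $\beta$.

We now expand in power sums. The scalar product \eqref{eq:pair} is a sum over the matchings of equal parts, where a matched pair of parts $d$ has weight $d(1-q^{-d})$. So the result is a sum over graphs, weighted by the inverse order of their automorphism groups, and its logarithm is the sum over the connected ones (compare \cite[\S3]{Me1}). These graphs are the covers $T$ of $\Gamma$ in which each vertex $u$ is decorated with a weight $\alpha_u\in\frac1N\ZZ/\ZZ$ and a common divisor $n_u$ of the parts of $\nu(u)$. A vertex contributes
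\[
\frac{\eta(\nu(u)/n_u;q^{n_u})}{n_u(1-q^{-n_u})},
\]
provided that \eqref{eq:int} holds before $\Psi_{n_u}$ is applied. This condition reads
\begin{equation}\label{eq:lin}
\frac{d_u}{n_u}\,e_v\alpha_u+\sum_{\varepsilon=uu'}\frac{d_\varepsilon}{n_u}\,\alpha_{u'}=0\quad\text{in }\QQ/\ZZ.
\end{equation}
The matrix of the system \eqref{eq:lin} is $I_T$ with its $u$-th row divided by $n_u$. Hence the system has $\det T/\prod_un_u$ solutions in $\QQ/\ZZ$. They lie in the kernel of $I_T$, so they are all killed by $N$. Summing over them gives the formula.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{th:main}
Suppose that $\Sigma$ is a rational homology sphere. Then for every $r\geq1$
\[
\sum_{n\mid r}\frac{a_{r/n}(X)}{n^2}=\sum_{T}\frac{\det T}{|\Aut T|}\,\prod_{\varepsilon}d_\varepsilon^{\,2}\,\prod_{u}c(\nu(u)),
\]
where $T$ runs over the covers of $\Gamma$ of degree $r$ which are trees.
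\end{theorem}
\begin{proof}
Take $r_0=r$. By Proposition~\ref{prop:graphs}, the coefficient of $z^r$ in $(1-q^{-1})\log\Gsm$ is the value at $q$ of a rational function $g_r$ with rational coefficients, which depends only on $\Gamma$. At $q=1$ each edge of $T$ gives a simple zero, and each vertex gives at most a simple pole. So the term of $T$ in $g_r$ vanishes to order at least $b_1(T)$. Hence $g_r$ is regular at $1$, only the trees contribute to $g_r(1)$, and $g_r(1)$ is the right hand side of the formula.

For all large primes $\ell$, the congruence $q\equiv1$ implies $g_r(q)\equiv g_r(1)$ modulo $\ell$. By Proposition~\ref{prop:cong}, the two sides of the formula are then congruent modulo all large primes. Therefore they are equal.
\end{proof}

\begin{corollary}\label{cor:top}
For every complex normal surface singularity, $a_r(X)$ depends only on the oriented link. For graphs of rational curves with a fixed underlying tree, it is a polynomial in the self-intersection numbers.
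\end{corollary}
\begin{proof}
The oriented link determines the graph of the minimal good resolution \cite{Ne}. Apply Proposition~\ref{prop:b1} and Theorem~\ref{th:main}. The numbers $e_v$ enter the formula only through the determinants.
\end{proof}

\begin{remark}
The only cover of degree one is $\Gamma$, so $a_1(X)=|H|$. This agrees with \cite{NR}. There the rank one modules form $|H|$ points in the rational case. In the minimally elliptic case with rational homology sphere link they form $|H|-1$ affine lines, a punctured line and a point. For a quotient singularity, Theorem~\ref{th:main} reads off from $\Gamma$ the number of irreducible representations of $\pi_1(\Sigma)$ in each dimension.
\end{remark}

\section{Modules of rank two and the Casson invariant}\label{sec:rank2}

Let $(m_{vw})$ be the inverse of $-I_\Gamma$. Since $\Gamma$ is a tree, $m_{vw}=\det(\Gamma\setminus[v,w])/|H|$, where $[v,w]$ is the path from $v$ to $w$, including its ends.

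\begin{theorem}\label{th:rank2}
If $\Sigma$ is a rational homology sphere, then
\begin{align*}
a_2(X)&=\frac{|H|^2}{8}\Bigl(\sum_v(\delta_v-1)(\delta_v-2)m_{vv}+\sum_{v\neq w}(\delta_v-2)(\delta_w-2)m_{vw}\Bigr)-\frac{|H|}4\\
&=-3|H|\,\lambda(\Sigma)-\frac{|H|^2}{8}\,(K^2+|V|)+\frac{|H|(|H|-1)}{4}.
\end{align*}
\end{theorem}
\begin{proof}
\emph{Step 1. The numbers $c(\nu)$ in degree two.} Put
\[
g(y)=\prod_{i=1}^\delta\tfrac12\bigl((1+y)\,p_1[Y_i]^2+(1-y)\,p_2[Y_i]\bigr).
\]
Then $\prod_i\tilde H_{(2)}[Y_i]=g(q)$ and $\prod_i\tilde H_{(1,1)}[Y_i]=g(t)$. By \eqref{eq:HLV}, the part of degree two of $\HH_\delta(q,t)$ is
\[
\frac1{q-t}\Bigl(\frac{g(q)}{q^2-1}-\frac{g(t)}{t^2-1}\Bigr)+\frac{g(1)}{2(q-1)(t-1)}-\frac{g(-1)}{2(q+1)(t+1)}=\frac{h(q)-h(t)}{q-t},
\]
where $h$ is the polynomial part of $g(y)/(y^2-1)$. Its value at $q=t=1$ is
\[
h'(1)=\tfrac14\bigl(g''(1)-g'(1)\bigr)+\tfrac18\bigl(g(1)-g(-1)\bigr).
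\]
The term $n=2$ in the definition of $c(\nu)$ adds $\frac18\prod_ip_2[Y_i]=\frac18g(-1)$. Expanding, we find the following. If $\nu$ consists of $j$ partitions $(2)$ and $\delta-j$ partitions $(1,1)$, then $c(\nu)=2^{\delta-j}C_j(\delta)$, where
\[
C_0=\frac{(\delta-1)(\delta-2)}{16},\qquad C_1=-\frac{\delta-2}{8},\qquad C_2=\frac18,\qquad C_j=0\quad(j\geq3).
\]

\emph{Step 2. The trees of degree two.} Let $T$ be such a tree. It has a vertex with $d_u=2$, since otherwise it would be two disjoint copies of $\Gamma$. All the edges between two such vertices have degree two, since $T$ has no cycle. So these vertices form a non-empty subtree $\Gamma'\subset\Gamma$, and $T$ consists of $\Gamma'$ and two copies of each component of $\Gamma\setminus\Gamma'$. Every non-empty subtree occurs once. Let $s$ be the number of vertices of $\Gamma'$, and let $j_v$ be the valency of $v$ in $\Gamma'$.

We have $|\Aut T|=\prod_{v\in\Gamma'}2^{\delta_v-j_v}$. Splitting $I_T$ into its symmetric and antisymmetric parts under the exchange of the copies gives $\det T=2^s|H|\det(\Gamma\setminus\Gamma')$. Thus $T$ contributes
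\[
2^s\,4^{s-1}\,|H|\det(\Gamma\setminus\Gamma')\prod_{v\in\Gamma'}C_{j_v}(\delta_v).
\]
This is zero unless $\Gamma'$ is a vertex or a path. A vertex $v$ gives $|H|^2(\delta_v-1)(\delta_v-2)m_{vv}/8$. A path from $v$ to $w\neq v$ gives $|H|^2(\delta_v-2)(\delta_w-2)m_{vw}/4$. By Theorem~\ref{th:main} the total is $a_2(X)+|H|/4$. This proves the first formula.

\emph{Step 3.} By \cite[\S5]{NN} we have
\begin{align*}
-24\lambda(\Sigma)/|H|&=\textstyle\sum_ve_v+3|V|+\sum_v(\delta_v-2)m_{vv},\\
K^2+|V|&=\textstyle\sum_ve_v+3|V|+2-\sum_{v,w}(\delta_v-2)(\delta_w-2)m_{vw}.
\end{align*}
Hence the bracket in the first formula equals $-24\lambda(\Sigma)/|H|-(K^2+|V|)+2$.
\end{proof}

\begin{corollary}\label{cor:casson}
Suppose that $\Sigma$ is an integral homology sphere.

(1) If $(X,x)$ is a complete intersection, whose Milnor fibre has Milnor number $\mu$ and signature $\operatorname{sign}$, then
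\[
a_2(X)=\frac\mu4+\frac38\bigl(\operatorname{sign}-8\lambda(\Sigma)\bigr).
\]
In particular, $a_2(X)=\mu/4$ for singularities of splice type.

(2) If $\Sigma$ is Seifert fibred, then for every analytic structure $a_2(X)$ is the Euler characteristic of the variety of irreducible two-dimensional representations of $\pi_1(\Sigma)$, up to conjugation.
\end{corollary}
\begin{proof}
\textit{(1)} The formulae of Laufer and Durfee (see \cite{NW}) are $\mu=12p_g+K^2+|V|$ and $-\operatorname{sign}=8p_g+K^2+|V|$. They give $-(K^2+|V|)/8=\mu/4+3\operatorname{sign}/8$. Now apply Theorem~\ref{th:rank2}. For splice type singularities $\operatorname{sign}=8\lambda(\Sigma)$ by \cite{NO}.

\textit{(2)} By Corollary~\ref{cor:top} we may replace $X$ by the Brieskorn complete intersection with the same link. It is of splice type, so $a_2(X)=\mu/4$. By \cite{ME} this is the Euler characteristic of the irreducible $SL(2,\CC)$-character variety. Every representation has trivial determinant, since $H=0$.
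\end{proof}

\begin{example}
Let $\Gamma$ be star-shaped, with three legs of determinants $\alpha_1,\alpha_2,\alpha_3$. Denote the central vertex by $0$ and the ends by $1,2,3$. Then $m_{00}=\alpha_1\alpha_2\alpha_3/|H|$, $m_{0i}=m_{00}/\alpha_i$, and $m_{ij}=m_{00}/(\alpha_i\alpha_j)$ for $i\neq j$. Theorem~\ref{th:rank2} becomes
\[
a_2(X)=\tfrac14\,|H|\,(\alpha_1-1)(\alpha_2-1)(\alpha_3-1).
\]

(a) For $D_n$, $E_6$, $E_7$, $E_8$ we get $n-3$, $3$, $3$, $2$. These are the numbers of coefficients equal to $2$ in the fundamental cycle, as the McKay correspondence requires.

(b) For the quotient singularity with $H=\ZZ/7$ and legs $2,3,5$, considered in \cite{NR}, we get $14$. This is the number of irreducible two-dimensional representations of the product of $\ZZ/7$ with the binary icosahedral group.

(c) The link of $x^2+y^3+z^{13}=0$ carries analytic structures with $p_g=2$ and with $p_g=1$. Already in rank one their parameter spaces have different dimensions. For all of them $a_1=1$ and $a_2=6$.
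\end{example}

\appendix
\section{}

The following lemma is an elementary case of the absence of higher poles in Donaldson--Thomas theory (compare \cite{KS}).

\begin{lemma}\label{lem:poles}
Let $\ell$ be a prime and $q>1$ an integer with $q\equiv1\pmod\ell$. Let $b_{ij}$ be integers, and let $d_i$ be positive integers prime to $\ell$. Then the coefficients defined by \eqref{eq:F} satisfy $(q-1)f_m\in\ZZ_{(\ell)}$ whenever $\sum_im_i<\ell$.
\end{lemma}
\begin{proof}
Put $f=\sum f_my^m$ and $F=\exp f$. Fix $i$. Let $S$ be the substitution $y_i\mapsto q^{-d_i}y_i$, and let $S'$ be the substitution $y_j\mapsto q^{b_{ij}+b_{ji}}y_j$ for all $j$. Comparing coefficients gives $F-SF=q^{b_{ii}}y_i\,S'F$, that is,
\[
\exp(Sf-f)=1-q^{b_{ii}}\,y_i\exp(S'f-f).
\]
Suppose that the claim holds in degrees less than $n$, where $n<\ell$. Then $S'f-f$ has coefficients in $\ZZ_{(\ell)}$ in these degrees. Hence the right hand side, and also its logarithm $Sf-f$, have coefficients in $\ZZ_{(\ell)}$ in degrees at most $n$. So $(q^{-d_im_i}-1)f_m\in\ZZ_{(\ell)}$ for every $m$ of degree $n$. Choose $i$ with $m_i>0$. Then $(q^{-d_im_i}-1)/(q-1)\equiv-d_im_i$ is a unit modulo $\ell$, and the claim follows in degree $n$.
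\end{proof}

\end{document}
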